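\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\fas}{\mathrm{fas}}
\newcommand{\slab}{\mathrm{sl}}
\newcommand{\run}{\mathrm{run}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\YES}{\textbf{YES}}
\newcommand{\NO}{\textbf{NO}}

\title{\textbf{Near-Linear Streaming and Query Hardness of Acyclicity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of telling an acyclic digraph from one in which a constant fraction of the arcs must be deleted to destroy all cycles. This is the Maximum Acyclic Subgraph problem with perfect completeness. We prove that for every $\delta>0$ there is an $\epsilon>0$ such that, when the fraction is $\epsilon$, any streaming algorithm with $p$ passes and $S$ bits of memory needs $pS\ge n^{1-\delta}$, even on bounded-degree digraphs. We also prove that testing acyclicity in the bounded-degree model needs $n^{1-\delta}$ queries, even with two-sided error and access to incoming arcs. Neither exponent can be raised beyond $1$. The query bound comes from a random digraph with arcs at many length scales, each of which hides the next. The streaming bound follows through a query-to-communication lifting theorem for products of permutations that preserves the exponent.
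\end{abstract}

\section{Introduction}

In the Maximum Acyclic Subgraph (MAS) problem we are given a digraph $G$ and want to keep as many arcs as possible without keeping a directed cycle. We write $\fas(G)$ for the least number of arcs that must be deleted. Half of the arcs can always be kept, and doing better in polynomial time is Unique Games-hard~\cite{GMR}.

Guruswami and Tao~\cite{GT}, building on the Max-CUT bound of Kapralov, Khanna and Sudan~\cite{KKS}, showed that a single-pass algorithm needs $\Omega(\sqrt n)$ space to distinguish satisfiable Unique Games from highly unsatisfiable ones. They were partly motivated by MAS, and asked whether small space suffices to distinguish an acyclic digraph from one whose largest acyclic subgraph is close to trivial. An $\Omega(\sqrt n)$ single-pass bound for beating the ratio $7/8$ was known from~\cite{GVV}.

Much has been learned since. Singer, Sudan and Velusamy~\cite{SSV} proved that one pass needs $\Omega(n)$ space to distinguish MAS value $1-\epsilon$ from $1/2+\epsilon$. Fei, Minzer and Wang~\cite{FMW1,FMW2} turned every integrality gap of the basic linear program for a finite CSP into a multi-pass bound $pS=\Omega(\sqrt n)$, and proved $pS=\Omega(n)$ for CSPs such as 3LIN. These results do not cover inputs that are exactly acyclic. Indeed, if the constraints $x_u<x_v$ over a finite alphabet have LP value $1$, then the expected label increases along every arc, so there is no gap to start from. Moreover, $\sqrt n$ can be the right answer for satisfiable instances of a binary CSP. Bipartite graphs can be told from graphs far from bipartite with $\tilde O(\sqrt n)$ queries~\cite{GR}, or with $O(\log n)$ passes and $\tilde O(\sqrt n)$ space~\cite{FR}.

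The same question about acyclicity is an old one in property testing. Bender and Ron~\cite{BR} proved that testing acyclicity of bounded-degree digraphs needs $\Omega(n^{1/3})$ queries. For testers that see only outgoing arcs, Chen, Randolph, Servedio and Sun~\cite{CRSS} proved $\tilde\Omega(n^{5/9})$ for one-sided error, and Yoshida~\cite{Yos} proved $\tilde\Omega(n^{2/3})$ for one-sided and $\Omega(\sqrt n)$ for two-sided error. To our knowledge these are the best bounds to date. In both models we therefore ask: \emph{can acyclicity, like bipartiteness, be tested at cost $n^c$ for some absolute constant $c<1$?}

\subsection{Our Results}

The answer is no in both models.

\begin{theorem}\label{main}
For every $\delta>0$ there are $\epsilon>0$ and $\Delta$ such that the following holds for all large $n$. Consider a randomized streaming algorithm with $p$ passes and $S$ bits of memory that reads the arcs of an $n$-vertex digraph of maximum degree at most $\Delta$. Suppose that with probability at least $2/3$ it accepts if the digraph is acyclic, and rejects if every acyclic subgraph has at most a $1-\epsilon$ fraction of the arcs. Then $pS\ge n^{1-\delta}$.
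\end{theorem}

\begin{theorem}\label{query}
For every $\delta>0$ there are $\epsilon>0$ and $\Delta$ such that the following holds for all large $n$. Any randomized algorithm that, with probability at least $2/3$, distinguishes acyclic $n$-vertex digraphs of maximum degree at most $\Delta$ from those with $\fas(G)\ge\epsilon\Delta n$ must make at least $n^{1-\delta}$ queries. This holds even if it may query both outgoing and incoming arcs.
\end{theorem}

The whole input can be read with $O(n)$ queries and stored in $O(n\log n)$ bits. So the optimal exponent in each model, taken over all constants $\epsilon$ and $\Delta$, is exactly $1$. Our $\epsilon$ depends on $\delta$. In particular, we do not obtain the soundness $1/2+\epsilon$ asked for in~\cite{GT}. The strength of Theorem~\ref{main} is in combining perfect completeness, a constant gap, an unrestricted number of passes and a near-linear bound.

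\subsection{Proof Structure}

Section~\ref{sec:query} proves Theorem~\ref{query}. The vertices have hidden positions on a line, and the arcs come in $K$ hidden levels. An arc of level $j<K$ jumps forward by a random distance on a scale that shrinks by a factor $L$ from each level to the next. Finer levels are much sparser. The acyclic and the far-from-acyclic distributions differ only at level $K$, and they are \emph{exactly} indistinguishable until the algorithm explores a long path of level-$K$ arcs.

To follow fine arcs, the algorithm has to recognize and avoid coarse ones. We show that it pays a factor of almost $L$ for each level that it strips away. The key step is a switching argument. If little has been explored below a path of fine arcs, then these arcs can be replaced by coarser ones, and everything below them moved accordingly, without changing what the algorithm has seen. Altogether the algorithm pays about $L^K$, which is almost $n$.

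Section~\ref{sec:stream} proves Theorem~\ref{main}. We encode the digraph as a permutation and split it into a product of constantly many random permutations, one for each player. The graph formed by the factors is essentially a subdivision of the original. We then show that $c$ bits of communication about the factors can be simulated with $c$ queries to the product, for all $c\le n^{1-\Omega(1)}$.

\subsection{Differences from Earlier Work}

The lower bounds of~\cite{BR,CRSS,Yos} use layered digraphs, and arcs at many scales appear in the MAS gap instance of~\cite{GMR}. Here the scales are hidden and serve to obstruct exploration. Earlier proofs control the cycles that the algorithm sees, or reveal hidden labels when it finds one. Our algorithm sees a great many undirected cycles, and we reveal nothing. We only count the explored vertices that a cycle can affect.

Hiding a graph in layers of permutations is a familiar idea in streaming~\cite{VY,AS}, as is the use of mixing in groups for communication bounds~\cite{GV}. Our simulation uses density-restoring partitions in the style of G\"o\"os, Pitassi and Watson~\cite{GPW}. Fei, Minzer and Wang~\cite{FMW1,FMW2} brought such decompositions and global hypercontractivity to streaming CSPs, and observed that their results act as liftings of particular query bounds. Theorem~\ref{lift} applies to an arbitrary query problem on permutations, at the price of subdividing the arcs. Its analytic input is an inequality of Keevash and Lifshitz~\cite{KL}.

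\section{Preliminaries}

Degrees count both incoming and outgoing arcs. A query in Theorem~\ref{query} asks for the $k$-th in-neighbor or out-neighbor of a vertex. A \emph{vertex query} returns all arcs at a vertex. Streams are in worst-case order. We write $(N)_k=N(N-1)\cdots(N-k+1)$, and ``whp'' means with probability $1-o(1)$.

We need expanders of large girth.

\begin{lemma}[\cite{Mar,BG}]\label{cayley}
Let $g_1=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $g_2=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. There are $c_0,h_0>0$ such that for every large prime $q$, the $4$-regular graph on $H=\mathrm{SL}_2(\mathbb F_q)$ with edges $\{a,ag_1\}$ and $\{a,ag_2\}$ has girth at least $c_0\ln q$, and every set $A$ with $|A|\le|H|/2$ has at least $h_0|A|$ boundary edges.
\end{lemma}

The next bound is standard.

\begin{lemma}\label{mart}
Suppose that, given the past, $N_t$ is Bernoulli with mean at most $\mu_t$ or is dominated by a Poisson variable of mean $\mu_t$, where $\mu_t$ is determined by the past. For $b,z>0$, with probability at least $1-e^{-z}$ we have $b\sum_{t\le T}N_t\le e^b\sum_{t\le T}\mu_t+z$ for all $T$.
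\end{lemma}
\begin{proof}
The process $\exp\big(\sum_{t\le T}(bN_t-e^b\mu_t)\big)$ is a nonnegative supermartingale starting at $1$.
\end{proof}

Call a nonempty set $X\subseteq S_N$ \emph{$\rho$-global} if a uniform element of $X$ extends any given partial injection of size $k$ with probability at most $\rho^k/(N)_k$. For $f:S_N\to\mathbb R$, let $f^{=d}$ be its projection onto the matrix coefficients of the irreducible representations whose Young diagram has first row of length $N-d$. Norms are taken under the uniform probability measure.

\begin{lemma}[Level-$d$ inequality, \cite{KL}]\label{leveld}
There is an absolute constant $C$ with the following property. Let $\rho>1$, let $X\subseteq S_N$ be $\rho$-global, and put $D=\ln(N!/|X|)$ and $f=e^D\mathbf 1_X$. Then $\|f^{=d}\|_2^2\le(C\rho^4D/d)^d$ for $1\le d\le\min(D/8,\,10^{-5}N)$.
\end{lemma}

\section{Multi-Scale Hidden Cycles}\label{sec:query}

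\subsection{Input distributions}

Fix an integer $K\ge3$. Let $d_K$ be a large absolute constant, and let $\kappa$ be a large integer depending on $K$. For $j=K-1,\dots,1$ define
\[
d_{>j}=\sum_{i>j}d_i,\qquad d_j=d_{>j}\,(8d_{>j})^{\kappa}.
\]
The integer $L$ tends to infinity, and $O(\cdot)$ hides constants depending on $K$. For $1\le j<K$ put
\[
r_j=\left\lceil\frac{\ln L}{\kappa\ln(8d_{>j})}\right\rceil,\qquad R_1=0,\qquad R_{j+1}=R_j+2r_j,\qquad R=(2K+1)(2R_K+1).
\]
These choices give
\begin{equation}\label{params}
(d_{>j}/d_j)^{r_j}\le 1/L,\qquad (8d_{>j})^{R_{j+1}}=O(L^{2K/\kappa}).
\end{equation}
Take the group $H$ of Lemma~\ref{cayley} for the least prime $q$ with $c_0\ln q>2R$. Put $m=5R|H|L^2$ and $\omega=L^{3K/\kappa}$. Since $R\le 4K(2K+1)(\ln L)/\kappa+O(1)$, we can choose $\kappa$ so that for large $L$,
\[
L^2\le m\le L^3,\qquad \omega^{10K}\le L^{1/10}.
\]
The quantity $\omega$ absorbs all small losses. It exceeds every fixed power of $\log L$.

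An \emph{address} is an element $u=(x,a,i)$ of the group $\mathbb Z\times H\times\mathbb Z_{L^2}$ with $0\le x<5RL^K$. Its \emph{slab} is $\slab(u)=\lfloor x/5R\rfloor$, its \emph{height} is $x\bmod 5R$, and its \emph{type} is $a$. There are $L^K$ slabs of $m$ addresses each, so there are $n=mL^K$ addresses. The \emph{middle} slabs are those in $[L^K/3,\,2L^K/3)$. Let $W_j=L^{K-j}$ for $1\le j\le K$.

For each level $j$ and each ordered pair $(u,v)$ of addresses, we independently place a Poisson number of \emph{level-$j$ arcs} from $u$ to $v$, with mean $\lambda_j(u,v)$. In both distributions, for $j<K$,
\[
\lambda_j(u,v)=\frac{d_j}{mW_j}\quad\text{if }1\le\slab(v)-\slab(u)\le W_j,
\]
and $\lambda_j(u,v)=0$ otherwise. Level $K$ is defined as follows.
\begin{itemize}
\item In the \YES{} distribution, the rate from $(x,a,i)$ to $(x+1,ag,i')$ is $d_K/(2L^2)$ for each $g\in\{g_1,g_2\}$ and each $i'$. All other rates are zero. Thus heights move by the permutation $\nu(h)=h+1\bmod 5R$, and the slab advances when the height wraps around.
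\item In the \NO{} distribution, the permutation $\nu$ is replaced inside the middle slabs by $\nu'$. Here $\nu'(h)=h$ for $2R\le h<3R$, $\nu'(2R-1)=3R$, and $\nu'(h)=\nu(h)$ for all other $h$. Arcs between different slabs are unchanged.
\end{itemize}
Write $\lambda=\sum_j\lambda_j$. Away from the two ends of the line, every address has total level-$j$ rate $d_j$ in each direction. A level-$j$ arc changes the slab by at most $W_j$.

Finally, the addresses receive uniformly random distinct names in $[n]$. A vertex query returns the directions of the arcs and the names of their other endpoints, sorted by name and direction, with parallel arcs in random order. Addresses and levels are hidden.

\begin{theorem}\label{hidden}
An algorithm making at most $Q=L^{K-2}$ vertex queries distinguishes \YES{} from \NO{} with advantage $o(1)$.
\end{theorem}

Before proving this, we check that the two distributions have the required gap.

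\begin{lemma}\label{gap}
A \YES{} instance is acyclic. A \NO{} instance has $\fas\ge n/16$ whp.
\end{lemma}
\begin{proof}
In a \YES{} instance every arc increases $x$. For \NO{}, fix a value of $x$ in a middle slab with height in $[2R,3R)$. The $n_0=|H|L^2$ addresses with this $x$ form a \emph{layer}. Let $F$ be half of the layer, and let $f_a$ be the fraction of its addresses of type $a$ that lie in $F$. The number of arcs from the rest of the layer into $F$ is Poisson with mean
\[
\frac{d_KL^2}{2}\sum_{a\in H}\ \sum_{g\in\{g_1,g_2\}}(1-f_a)f_{ag}.
\]
Let $A\subseteq H$ contain each $a$ independently with probability $f_a$. The double sum is the expected number of arcs $a\to ag$ entering $A$. As many such arcs enter $A$ as leave it, and $|A|$ is concentrated around $|H|/2$. By Lemma~\ref{cayley} the double sum is therefore at least $h_0|H|/8$. For large $d_K$, the Poisson variable is less than $n_0$ with probability at most $4^{-n_0}$.

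By a union bound, whp this happens for no $F$ and no layer. Taking $F$ to be the first half of a linear order shows that each layer needs $n_0$ deletions. These layers contain $(1/15-o(1))n$ addresses.
\end{proof}

\subsection{The exploration forest}

Fix a deterministic algorithm that never repeats a query. We divide its run into \emph{steps}. If it is about to query a name it has not seen, there is first a \emph{root step}, in which that vertex is \emph{born}. In a \emph{query step}, the previously unknown (\emph{new}) arcs at the queried vertex are read in order. If the other endpoint of such an arc is not yet born, it is born as a child of the queried vertex, and the arc is a \emph{tree arc}. The resulting forest is determined by the transcript. Its arcs may point either way.

A \emph{configuration} for a transcript consists of an injective map $\phi$ from the born names to addresses, together with a level for each known arc. Let $B$ be the set of queried names and let $\Lambda(u)=\sum_v(\lambda(u,v)+\lambda(v,u))$. The joint probability of the transcript and the configuration is a constant, depending only on the transcript, times the \emph{weight}
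\begin{equation}\label{weight}
\prod_{\text{known arcs }e=(u,v)}\lambda_{\mathrm{level}(e)}(\phi u,\phi v)\ \cdot\ \exp\Big(-\sum_{u\in B}\Lambda(\phi u)+\sum_{u,v\in B}\lambda(\phi u,\phi v)\Big).
\end{equation}
The constant is the same under \YES{} and \NO{}. Given the transcript and the configuration, arcs between unqueried addresses are still independent Poisson variables, and a new root is uniform among the unborn addresses. We identify a born vertex with its address when this causes no confusion.

\begin{definition}
Let $\run_j(v)$ be the number of consecutive tree arcs of level at least $j$ on the way from $v$ towards its root. The vertex $v$ is \emph{$j$-deep} if $\run_j(v)\ge R_j$. It is a \emph{$j$-entry} if $\run_j(v)=0$.
\end{definition}

The main work is to show that the algorithm cannot follow level-$K$ arcs very far.

\begin{lemma}\label{shallow}
Under \YES{}, whp the following holds at the end of the run for every middle slab $y$. The slab contains no $K$-deep vertex, and the slabs $y-1,y,y+1$ together contain at most $2K+1$ $K$-entries.
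\end{lemma}

\subsection{Stripping one level at a time}

Throughout this subsection the input is drawn from \YES{}. The algorithm may learn a great deal near the ends of the line, so we cut them off. Choose two \emph{cut} slabs uniformly from $[L^K/8,L^K/4]$ and $[3L^K/4,7L^K/8]$, independently of everything else. The \emph{zone} $Z$ consists of the slabs between them. The following events hold whp.
\begin{itemize}
\item[(E1)] All degrees are at most $\omega-1$. For each $j<K$, every ball of radius $R_{j+1}$ in the undirected graph of arcs of level greater than $j$ has at most $\omega$ vertices.
\item[(E2)] For each $j\le K$, at most $\omega^3W_j/L^2$ vertices are ever born within $4\omega W_j$ slabs of a cut.
\end{itemize}
For (E1), degrees are $O(\log n)$ whp. In a breadth-first search, a sphere of size at most $z$ is followed by one dominated by $\mathrm{Poisson}(2d_{>j}z)$. If $z$ is at least a large multiple of $\log n$, this exceeds $8d_{>j}z$ with probability at most $n^{-3}$. So the balls have size $O((8d_{>j})^{R_{j+1}}\log n)\le\omega$ by~\eqref{params}. For (E2), on (E1) at most $\omega Q$ vertices are born. Each is that close to a cut with probability $O(\omega W_j/L^K)$, and Markov's inequality applies.

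Put
\[
\theta_j=\omega^{10j},\qquad M_j=\theta_jW_j/L,\qquad U_j=3\theta_j\lceil W_j/L\rceil .
\]
Note that $M_1\ge\omega Q$, $M_{j+1}=\omega^{10}M_j/L$ and $M_K<1$. Call the state \emph{regular} if all queried vertices have degree at most $\omega-1$ and, for all $j\le K$:
\begin{itemize}
\item[(D$_j$)] at most $M_j$ born vertices in $Z$ are $j$-deep;
\item[(I$_j$)] for each slab $y$ in $Z$, at most $U_j$ born vertices lie within $W_j$ slabs of $y$.
\end{itemize}
Let $\tau$ be the first step after which the state is not regular, or the last step if there is none. We will show that whp the state after step $\tau$ is regular, so that the run ends at $\tau$.

After a step $t\le\tau$ in which at most $\omega$ vertices are born, the bounds (I$_j$) for $j\le K$ and (D$_j$) for $j<K$ still hold with an extra factor $2$. Whenever the bounds (I$_j$) hold with this factor, every address $z$ in $Z$ satisfies
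\begin{equation}\label{sparse}
\sum_{u\text{ born}}\big(\lambda(z,u)+\lambda(u,z)\big)\ \le\ \sum_{j<K}\frac{2U_jd_j}{mW_j}+\frac{U_Kd_K}{L^2}\ \le\ L^{-3/2}.
\end{equation}

Fix $j<K$ and write $r=r_j$. We bound the number of $(j+1)$-deep vertices in terms of $M_j$. An arc of level $i<K$ is \emph{fragile} if the slab difference of its endpoints is at most $\omega W_i/L$ or more than $W_i-\omega W_i/L$. Any other arc of level $i$ keeps its rate when that difference changes by at most $\omega W_i/L$. A born vertex becomes \emph{marked} when
\begin{enumerate}
\item[(a)] its own query returns a new arc that is fragile or is not a tree arc; or
\item[(b)] in a step after its birth, the query of another vertex returns a new arc to or from it; or
\item[(c)] it is born within $2\omega W_j$ slabs of a cut.
\end{enumerate}
Let $T(u)$ consist of $u$ and its current descendants through tree arcs of level at least $j$. The vertex $u$ is \emph{heavy} once $T(u)$ contains a marked vertex or more than $L$ vertices.

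A \emph{candidate} is a vertex $v$ in $Z$ with $\run_{j+1}(v)\ge R_j+r$. It is \emph{late} if its $r$-th ancestor is heavy at the end of the step in which $v$ is born, and \emph{early} otherwise. The switching argument shows that early candidates arise only by chance.

\begin{lemma}\label{switch}
The expected number of early candidates born in steps $t\le\tau$ with at most $\omega$ births is at most $8M_j/L$.
\end{lemma}
\begin{proof}
Fix the cuts, a step $t$, a transcript through step $t$, and a name $v$ born in that step. Let $\mathcal A$ be the set of configurations in which $v$ is counted by the lemma. Let $\mathcal C$ be the set in which $v$ is among the first $2M_j$ $j$-deep vertices born in $Z$. We show that the weight of $\mathcal A$ is at most $4/L$ times the weight of $\mathcal C$. Summing over $t$, the transcript and $v$ then proves the lemma.

Let $v_0,v_1,\dots,v_r=v$ be the tree path from the $r$-th ancestor of $v$. Consider configurations in which all $r$ arcs of this path have level at least $j$. Put $T_k=T(v_k)\setminus T(v_{k+1})$ for $1\le k<r$, and $T_r=\{v\}$. These sets depend only on the levels of the arcs off the path. Call their elements \emph{movable}. Two such configurations are \emph{equivalent} if they agree on
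\begin{itemize}
\item the levels of all arcs off the path,
\item the addresses of all vertices that are not movable, and
\item the group elements $\phi(v_k)^{-1}\phi(z)$ for all $k$ and all $z\in T_k$.
\end{itemize}
A member of an equivalence class is specified by the levels on the path and the addresses of $v_1,\dots,v_r$. It suffices to compare weights within a class that contains some $\phi_0\in\mathcal A$. We write a configuration as its address map.

In $\phi_0$, the set $T(v_0)$ has at most $L$ vertices and no marks. By (c), it lies in $Z$ at distance more than $2\omega W_j$ from the cuts. By (a) and (b), every known arc at a movable vertex is a tree arc and is not fragile. (A non-tree arc that arrives in the step of a vertex's birth marks its parent, and the parent of a movable vertex is in $T(v_0)$.)

Take any member of the class whose path arcs have positive rate. Each movable vertex lies within $2rW_j+1\le\omega W_j$ slabs of its position in $\phi_0$, so it stays in $Z$ and its value of $\Lambda$ is unchanged. The rates of all arcs off the path are also unchanged, for the following reasons.
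\begin{itemize}
\item An arc of level $i\ge j$ at a movable vertex lies inside some $T_k$, which is moved by a left multiplication. This preserves $\lambda_K$ and changes slab differences by at most $1\le\omega W_i/L$ for $i<K$.
\item An arc of level $i<j$ at a movable vertex leads to a child that is not movable. Its slab difference changes by at most $\omega W_j\le\omega W_i/L$.
\end{itemize}
So~\eqref{weight} equals $w_0\,w_{\rm path}\,e^{P}$. Here $w_0$ is constant on these members, $w_{\rm path}$ is the product of the $r$ rates on the path, and $P\ge0$ is the sum of $\lambda$ over pairs of queried vertices of which at least one is movable.

For members of $\mathcal A$, inequality~\eqref{sparse} gives $P\le L\cdot L^{-3/2}$. Their path arcs all have level greater than $j$, so their total weight in the class is at most $2w_0\,d_{>j}^{\,r}$.

Now give all path arcs level $j$. Choose the addresses of $v_1,\dots,v_r$ in turn, each uniformly among the $mW_j$ addresses allowed by its predecessor and the direction of the arc. The sum of $w_{\rm path}$ over all choices is $d_j^{\,r}$. A choice is a configuration if it is injective. Given the choices for $v_1,\dots,v_{k-1}$, each $z\in T_k$ is uniform over $mW_j$ addresses lying in $W_j+1$ consecutive slabs of $Z$. It must avoid at most $2U_j$ fixed vertices and at most $L$ moved ones. So injectivity fails with probability at most $L(2U_j+L)/(mW_j)=o(1)$.

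In every injective choice, the values of $\run_j$, membership in $Z$ and the order of birth are the same as in $\phi_0$. Since $\phi_0\in\mathcal C$, all these configurations lie in $\mathcal C$. Their total weight is at least $w_0d_j^{\,r}/2$. By~\eqref{params}, the ratio of the two weights is at most $4/L$.
\end{proof}

Late candidates are handled by a charging argument.

\begin{lemma}\label{deep}
Whp, (D$_{j+1}$) holds after step $\tau$.
\end{lemma}
\begin{proof}
We first count the $j$-deep vertices of $Z$ that are marked through (a) or (b) by step $\tau$. These vertices were born before step $\tau$, so they are among at most $M_j$ vertices. When one of them is queried, the expected number of fragile new arcs is $O(\omega/L)$. The expected number of new non-tree arcs is at most $L^{-3/2}+O(L^{-2})$, by~\eqref{sparse} and a count of parallel arcs. Also by~\eqref{sparse}, the conditional means of the numbers of arcs causing (b) add up to at most $M_jL^{-3/2}$ over all steps up to $\tau$.

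So whp there are at most $\omega^2M_j/L$ such marked vertices. By Lemma~\ref{switch}, whp at most $\omega M_j/L$ early candidates are born by step $\tau$. Assume these bounds, (E1) and (E2).

Let $u$ be a late candidate that is heavy by step $\tau$. Consider $T(u)$ at the end of the step $t_u$ in which $u$ became heavy. If it contains a vertex marked through (c), take that vertex as the \emph{witness} of $u$. Otherwise $T(u)$ consists of $j$-deep vertices of $Z$. Take as the witness one of them that is marked, or the whole set if there is none. In the last case the witness has more than $L$ vertices.

Each vertex $z$ belongs to at most $2r$ witnesses. To see this, suppose $z$ is in the witness of $u$. Suppose also that a late candidate $u'$ lies strictly between them on the tree path, at a depth congruent to that of $u$ modulo $r$. The $r$-th ancestor of $u'$ is in $T(u)$ and was heavy when $u'$ was born. So $t_u$ is no later than the birth of $u'$, which precedes the birth of $z$. This is a contradiction. Hence, within each residue class of depths, $u$ is either $z$ itself or the nearest late candidate above $z$.

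Since $\omega^3W_j/L^2\le M_j/L$, the number of heavy late candidates is at most
\[
2r\big(\omega^3W_j/L^2+\omega^2M_j/L+2M_j/L\big)\le\omega^3M_j/L.
\]

Finally, let $v$ be a $(j+1)$-deep vertex of $Z$. By (E2), at most $M_j/L$ such vertices lie within $\omega W_j$ slabs of a cut. For any other $v$, both $v$ and its $r$-th ancestor $u$ are candidates. Either $v$ is early, or $u$ is early, or $u$ is both late and heavy. In each case $v$ is within distance $r$ of a vertex we have counted, along arcs of level greater than $j$. By (E1), the number of $(j+1)$-deep vertices in $Z$ is at most
\[
M_j/L+\omega\big(\omega M_j/L+\omega^3M_j/L\big)\le M_{j+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{shallow}]
Assume (E1) and (E2). Then (D$_1$) holds throughout, and by Lemma~\ref{deep} whp all the (D$_j$) hold after step $\tau$. We next verify the (I$_j$).

Fix $j\ge2$, a slab $y$ in $Z$, and an interval $J$ of slabs within $\omega W_j$ of $y$. A $j$-entry in $J$ is either a root or is reached by a new arc of some level $i<j$. Each root lands in $J$ with probability at most $2|J|/L^K$. An arc of level $i$ into $J$ must come from a queried vertex within $2W_i$ slabs of $y$. Up to step $\tau$ there are at most $4U_i$ such vertices, by (I$_i$) before step $\tau$ and by (E2). Each of them contributes a Poisson number of arcs with mean at most $2d_i|J|/W_i$. So the conditional means of the numbers of $j$-entries born in $J$ add up, through step $\tau$, to at most
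\begin{equation}\label{entries}
\frac{2Q|J|}{L^K}+\sum_{i<j}\frac{8U_id_i|J|}{W_i}=O\Big(\frac{\theta_{j-1}|J|}{L}\Big).
\end{equation}
Apply Lemma~\ref{mart} with $b=1$ and $z=O(\log n)$, and take a union bound. Whp every such $J$ contains $O(\theta_{j-1}|J|/L+\log n)$ $j$-entries after step $\tau$.

The born vertices within $W_j$ slabs of $y$ are of three kinds. Those outside $Z$ are bounded by (E2), and the $j$-deep ones in $Z$ are bounded by (D$_j$). Each remaining vertex descends by fewer than $R_j$ arcs of level at least $j$ from a $j$-entry within $\omega W_j$ slabs of $y$. By (E1) there are at most $\omega\cdot O(\theta_{j-1}\omega W_j/L+\log n)$ of those, and there are none if $j=1$. Each of the three counts is at most $\theta_j\lceil W_j/L\rceil$, which gives (I$_j$).

Thus whp the state after step $\tau$ is regular, and $\tau$ is the last step. As $M_K<1$, the zone contains no $K$-deep vertex. For $j=K$ and $J=\{y-1,y,y+1\}$, the sum~\eqref{entries} is $o(L^{-1/2})$. Lemma~\ref{mart} with $b=\frac12\ln L$ and $z=(K+\frac12)\ln L$ then bounds the number of $K$-entries in $J$ by $2K+1$, with failure probability $L^{-K-1/2}$. A union bound over the slabs completes the proof.
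\end{proof}

\subsection{Indistinguishability}

\begin{proof}[Proof of Theorem~\ref{hidden}]
By averaging we may assume that the algorithm is deterministic. Fix a complete transcript. For an address map $\phi$, let $O_y\subseteq H$ be the set of types of born vertices in slab $y$. Call $\phi$ \emph{good} if, for every middle slab $y$, the subgraph of the Cayley graph induced by $O_y$ has no path of length $R$.

Under \YES{} the map is good whp. Indeed, by Lemma~\ref{shallow}, each born vertex of slab $y$ descends by fewer than $R_K$ level-$K$ arcs from one of at most $2K+1$ entries in slabs $y-1,y,y+1$. So $O_y$ is covered by $2K+1$ balls of radius $R_K$. A path of length $R$ would have at least $2R_K+2$ vertices in one ball, two of them more than $2R_K$ apart along the path. This yields a cycle of length at most $R+2R_K\le 2R$, contradicting the girth.

For good $\phi$, each component of $O_y$ is a tree of diameter less than $R$. Hence there is a function $\eta:O_y\to\mathbb Z$ with $|\eta|<R$ and $\eta(ag)=\eta(a)+1$ whenever $a,ag\in O_y$ and $g\in\{g_1,g_2\}$. Choose $\eta$ by a rule that depends only on $O_y$. Define permutations of the heights by
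\[
\Psi_a=(\nu')^{\eta(a)}\circ\nu^{-\eta(a)}.
\]
Then $\Psi_{ag}\circ\nu=\nu'\circ\Psi_a$ whenever $a,ag\in O_y$. The permutations $\nu$ and $\nu'$ agree on $[3R,5R)\cup[0,2R-2]$, so each $\Psi_a$ fixes the heights $0$ and $5R-1$.

Obtain $\phi'$ from $\phi$ by applying $\Psi_a$ to the height of every born vertex of type $a$ in each middle slab. Slabs and types are unchanged. So $\phi'$ is injective, and $\phi$ can be recovered from $\phi'$. For all born $u,v$ and every level $j$, the \NO{} rate from $\phi'u$ to $\phi'v$ equals the \YES{} rate from $\phi u$ to $\phi v$:
\begin{itemize}
\item for $j<K$, because slabs are unchanged;
\item for level $K$ within a slab, because $\Psi_{ag}\circ\nu=\nu'\circ\Psi_a$ and height $5R-1$ is fixed;
\item for level $K$ between slabs, because heights $0$ and $5R-1$ are fixed.
\end{itemize}
The values of $\Lambda$ agree as well. By~\eqref{weight}, the probability of the transcript under \NO{} is at least the probability under \YES{} of the transcript together with a good $\phi$. The total variation distance is therefore at most the \YES{} probability that $\phi$ is not good, which is $o(1)$.
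\end{proof}

\begin{proof}[Proof of Theorem~\ref{query}]
Choose $K$ with $5/(K+3)<\delta$. As $n\le L^{K+3}$, we have $Q\ge n^{1-5/(K+3)}$. Delete all arcs at vertices of degree greater than $\Delta$, and merge parallel arcs. Degrees are Poisson with bounded mean, so for a large constant $\Delta$ this removes at most $n/10^4+o(n)$ arcs in expectation.

By Lemma~\ref{gap} and Markov's inequality, \YES{} instances remain acyclic and \NO{} instances have $\fas\ge n/20$ with probability at least $0.98$. A query to the new graph can be answered with $\Delta+1$ vertex queries to the old one. A tester making fewer than $n^{1-\delta}$ queries would thus have advantage at least $0.3$, contradicting Theorem~\ref{hidden}.

The values of $n$ for consecutive $L$ differ by a factor $O(1)$. Padding with isolated vertices gives the theorem for all large $n$.
\end{proof}

\section{Reduction to Streaming Algorithms}\label{sec:stream}

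Let $A_N$ be the group of even permutations of $[N]$. A \emph{query} to $\pi\in A_N$ returns $\pi(x)$ or $\pi^{-1}(x)$ for a chosen $x$. A \emph{random sharing} of $\pi$ among $2s$ players is a uniform tuple $(\sigma_1,\dots,\sigma_{2s})\in A_N^{2s}$ with $\sigma_{2s}\cdots\sigma_1=\pi$. Player $i$ holds $\sigma_i$, and the players communicate on a shared blackboard.

\begin{theorem}\label{lift}
Fix $0<\gamma<1/2$ and let $s=\lceil24/\gamma\rceil$. Let $\Pi$ be a protocol for $2s$ players that communicates at most $c$ bits, where $1\le c\le N^{1-2\gamma}$. There is a randomized algorithm making at most $c$ queries to $\pi$ whose output, for every $\pi\in A_N$, is within total variation distance $o(1)$ of the output of $\Pi$ on a random sharing of $\pi$. The $o(1)$ term depends only on $N$ and $\gamma$.
\end{theorem}

\subsection{Products of global sets}

The simulation rests on the following mixing property.

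\begin{lemma}\label{mix}
Let $N$ be large. Let $X_1,\dots,X_s\subseteq A_N$ be $N^{\gamma/10}$-global with $\ln(N!/|X_i|)\le N^{1-\gamma}$. If the $\sigma_i\in X_i$ are uniform and independent, then for every $\pi\in A_N$,
\[
\Pr[\sigma_s\cdots\sigma_1=\pi]=(1\pm N^{-2})/|A_N|.
\]
\end{lemma}
\begin{proof}
Write $D^*=N^{1-\gamma}$. For a Young diagram $Y$ with $N$ cells, let $F_i(Y)$ be the average over $X_i$ of the corresponding unitary representation. By Fourier inversion, $N!$ times the probability above equals $2$, from the trivial and sign representations, plus an error of magnitude at most
\[
\sum_Y(\dim Y)^2\prod_i\|F_i(Y)\|_{\rm op},
\]
where the sum is over all other $Y$.

Let $d(Y)$ be $N$ minus the length of the longest row or column of $Y$. At most $2^{d+1}$ diagrams have $d(Y)=d$. Transposing $Y$ does not change the representation on $A_N$, up to equivalence, so we may assume that the first row has length $N-d$. Let $f$ be the density of $X_i$ and put $D=\ln(N!/|X_i|)$. Parseval's identity gives
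\[
\|F_i(Y)\|_{\rm op}^2\le\|f^{=d}\|_2^2/\dim Y,\qquad\|f^{=d}\|_2^2\le\|f\|_2^2=e^D .
\]

Suppose first that $1\le d\le4D^*$. Then $\|f^{=d}\|_2^2\le(C'N^{0.4\gamma}D^*/d)^d$ for an absolute constant $C'$. This follows from Lemma~\ref{leveld} if $d\le D/8$, and from $e^D\le e^{8d}$ otherwise. We also have
\[
(N/2d)^d\le\tbinom{N-d}{d}\le\dim Y\le N^d .
\]
For the lower bound, start the first row of a standard tableau with $1,\dots,d$ and choose freely which $d$ other numbers go below that row. Hence $\|F_i(Y)\|_{\rm op}\le N^{-\gamma d/4}$. These diagrams contribute at most $\sum_{d\ge1}2^{d+1}N^{2d-6d}\le N^{-3}$.

Now suppose that $d>4D^*$. Filling the antidiagonals of $Y$ one after another, each in any order, gives standard tableaux. There are at most $\max(N-d,\,N/2+1)$ antidiagonals, and $a!\ge2^{a-1}$. So $\dim Y\ge2^{\min(d,\,N/2-1)}\ge e^{2D^*}$, and therefore $\|F_i(Y)\|_{\rm op}\le(\dim Y)^{-1/4}$. As $s\ge24$, these diagrams contribute at most
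\[
\sum_{4D^*<d\le N}2^{d+1}\,2^{-4\min(d,\,N/2-1)}=2^{-\Omega(D^*)}.\qedhere
\]
\end{proof}

\subsection{Simulating a protocol}

\begin{proof}[Proof of Theorem~\ref{lift}]
We may fix the coins of $\Pi$. Divide the players into a left half with product $\alpha=\sigma_s\cdots\sigma_1$ and a right half with product $\beta=\sigma_{2s}\cdots\sigma_{s+1}$, so that $\beta\alpha=\pi$. Picture the shares as matchings between consecutive layers of $N$ wires. A \emph{thread} of a half is a path through its $s$ matchings. It is identified by its wire in the middle layer, which the two halves share.

\smallskip\noindent\textbf{An extended protocol.}
We make the players announce more than $\Pi$ requires. The state records, for each player $i$, the set $X_i\subseteq A_N$ of shares consistent with her announcements, and a partial injection $\zeta_i$ of \emph{fixed} pairs common to all of them. With $N_i=N-|\zeta_i|$, we view $X_i$ as a set of bijections between her $N_i$ free inputs and $N_i$ free outputs. Put
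\[
D_i=\ln(N_i!/|X_i|)\ge0,\qquad D=\sum_iD_i,\qquad \rho=(N/2)^{\gamma/10}.
\]
Initially $X_i=A_N$ and $\zeta_i$ is empty. We use two operations.

\emph{Tracing} some threads means that the players of a half successively announce and fix their pairs along these threads.

\emph{Cleaning} by player $i$ uses the following partition of $X_i$. Start with $B=X_i$. While $B$ is nonempty and not $\rho$-global on the free wires, pick by a fixed rule a partial injection that violates the definition. Remove from $B$, as one part, all shares that extend it. The final $B$, if nonempty, is the last part. The player announces the part containing her share and fixes the pairs of its partial injection. The last part fixes nothing.

The extended protocol runs in \emph{phases}, in each of which only one half is \emph{active}.
\begin{enumerate}
\item If both halves have fixed threads at the same middle wires, the active half is the one containing the next speaker of $\Pi$, who sends her bit. (If $\Pi$ has ended, we stop with its output.) Otherwise the half with fewer threads is active, and it traces the threads at the middle wires that it lacks.
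\item The active players clean in turn. Whenever one of them fixes new pairs, the others trace the threads through these pairs, and the round of cleaning starts again. The phase ends when all $s$ players have cleaned without fixing anything.
\end{enumerate}
Between phases, all the $X_i$ are $\rho$-global, the fixed pairs of each half form complete threads, and the middle wires of one half include those of the other. Let $k$ be the number of threads created by cleaning so far. We \emph{abort} between phases if $k>c$ or $D>(N/2)^{1-\gamma}$.

Each phase sends a bit of $\Pi$ or copies at least one thread. So there are at most $c+k$ phases and at most $s(c+2k)$ cleanings.

\smallskip\noindent\textbf{The query algorithm.}
Given $\pi$ and the announcements, the true shares are uniform among the tuples in $\prod_iX_i$ with product $\pi$. Consider the start of a phase, say with the left half active. Let $b$ be the partial injection given by the fixed threads of the right half. Define
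\[
\mathcal E=\Big\{(\sigma_1,\dots,\sigma_s)\in X_1\times\dots\times X_s:\ \alpha\big(\pi^{-1}(b(w))\big)=w\ \text{ for all }w\in\mathrm{dom}(b)\Big\}.
\]
The probability of a left tuple is proportional to the number of right tuples with product $\pi\alpha^{-1}$. This number is zero outside $\mathcal E$. On $\mathcal E$, the permutation $\pi\alpha^{-1}$ is an even extension of $b$.

Apply Lemma~\ref{mix} to the right half on its free wires, of which there are at least $N/2$. Each $X_i$ has a single parity on these wires, so we can number the layers successively to make all its elements even. The lemma shows that the number of right tuples is constant on $\mathcal E$ up to a factor $1\pm O(N^{-2})$. So the left shares are within distance $O(N^{-2})$ of uniform on $\mathcal E$. The case of the right half is symmetric.

The query algorithm runs each phase on a fresh uniform sample from $\mathcal E$. To determine $\mathcal E$, it needs one query for each thread that the active half lacks. It therefore makes at most $c$ queries. There are at most $2c$ phases before an abort or the end, so its sequence of states is within distance $O(c/N^2)$ of the true one.

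\smallskip\noindent\textbf{Aborts are rare.}
We bound the expected change of $D+k\ln\rho$ in each operation of the query algorithm. After item 1 of a phase, the active shares are uniform on the product of their current sets.
\begin{itemize}
\item A bit of $\Pi$ increases $D$ by at most $\ln2$ in expectation.
\item Suppose item 1 traces $l$ threads when the active half has $N'$ free wires per layer. By Lemma~\ref{mix} for the active half, $\mathcal E$ has density $(1\pm o(1))/(N')_l$ in the product of its sets. The wires announced in the $s-1$ inner layers have entropy at most $(s-1)\ln(N')_l$. Meanwhile $\sum_i\ln N_i!$ drops by $s\ln(N')_l$. So $D$ increases by at most $1$ in expectation.
\item A player who traces $l$ pairs in item 2 announces a variable of entropy at most $\ln(N_i)_l$. So $D$ does not increase in expectation.
\item Suppose a cleaning player announces a part that was removed from the set $B$ and fixes $l\ge0$ pairs. The part has size at least $|B|\rho^l/(N_i)_l$. So $D_i$ increases by at most $\ln(|X_i|/|B|)-l\ln\rho$, while $k$ increases by $l$. The expectation of $\ln(|X_i|/|B|)$ is at most $\int_0^1\ln(1/u)\,du=1$.
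\end{itemize}
Thus each phase and each cleaning contributes at most $1$. At termination,
\[
\E[D]+\E[k]\ln\rho\ \le\ 2s\ln2+(s+1)c+(2s+1)\E[k].
\]
Hence $\E[D]=O(c)$ and $\E[k]=O(c/\log N)$. By Markov's inequality the query algorithm aborts with probability $O(N^{-\gamma}+1/\log N)=o(1)$. Unless it aborts, the extended protocol returns the output of $\Pi$, and the theorem follows.
\end{proof}

\subsection{Encoding a digraph as a permutation}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\delta<1$. Apply Theorem~\ref{query} with $\delta/2$ to get constants $\epsilon_0$ and $\Delta$. Let $G$ be an input to that problem with vertex set $V$. Define a permutation $\pi_G$ of $V\times[\Delta]\times\{0,1\}$ as follows.
\begin{itemize}
\item If the $k$-th outgoing arc of $v$ is the $k'$-th incoming arc of $w$, map $(v,k,0)\mapsto(w,k',0)$ and $(w,k',1)\mapsto(v,k,1)$.
\item If $v$ has no $k$-th outgoing arc, map $(v,k,0)\mapsto(v,k,1)$.
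\item If $w$ has no $k'$-th incoming arc, map $(w,k',1)\mapsto(w,k',0)$.
\end{itemize}
Let $\pi$ consist of two disjoint copies of $\pi_G$, corresponding to two copies of $G$. It is an even permutation of $N=4\Delta|V|$ points, and a query to $\pi$ costs $O(\Delta)$ queries to $G$.

Take $\gamma=\delta/3$ and a random sharing of $\pi$ among $2s$ players. Build a digraph $G'$ on the two copies of $V$ together with $2s+1$ layers of $N$ wires, numbered $0,\dots,2s$. Player $i$ contributes the matching $\sigma_i$, directed from layer $i-1$ to layer $i$. We also add fixed arcs from each vertex $v$ to the wires $(v,k,0)$ of layer $0$, and from the wires $(v,k,0)$ of layer $2s$ to $v$.

Each arc in the two copies of $G$ becomes a directed path through the layers. Every other path through the layers starts at a source or ends at a sink, so it lies on no cycle. Hence $\fas(G')=2\,\fas(G)$ for every sharing. The digraph $G'$ has bounded degree and $\Theta(|V|)$ vertices and arcs. It is acyclic if $G$ is. If $\fas(G)\ge\epsilon_0\Delta|V|$, then an $\epsilon$ fraction of the arcs of $G'$ must be deleted, for a constant $\epsilon>0$. Given $n$, we choose $|V|=\Theta(n)$ and pad $G'$ with isolated vertices.

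Suppose the streaming algorithm has $pS<n^{1-\delta}$. The players run it on $G'$, with the first player supplying the fixed arcs, and write its memory on the blackboard at each handover. This uses $c=O(n^{1-\delta})\le N^{1-2\gamma}$ bits. Theorem~\ref{lift} turns the protocol into an algorithm for $G$ with $O(n^{1-\delta})$ queries and error at most $1/3+o(1)$. A constant number of repetitions brings the error below $1/3$. This contradicts Theorem~\ref{query} for large $n$.
\end{proof}

\section{Conclusion}

Acyclicity cannot be tested at cost $n^c$ for any absolute constant $c<1$, either by queries or by a streaming algorithm with any number of passes. In this respect it is much harder than bipartiteness, although in both problems a violation is certified by a single cycle.

Our gap $\epsilon$ decreases rapidly with $\delta$, because each level must be far denser than the next. The main remaining question is whether this is necessary. Is there a fixed $\epsilon$ for which $n^{1-o(1)}$ queries are needed, or is there a tester with $n^{1-f(\epsilon)}$ queries for some $f(\epsilon)>0$? It would also be interesting to determine the streaming complexity of distinguishing acyclic digraphs from those of MAS value $1/2+\epsilon$. Our reduction cannot reach that regime, since subdividing arcs shrinks the gap.

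Finally, Theorem~\ref{lift} is not specific to acyclicity. It should transfer other bounded-degree query lower bounds to multi-pass streaming with the same exponent, whenever the problem tolerates subdivision of the edges.

\end{document}
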